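\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\H{\mathcal{H}}
\def\G{\mathcal{G}}
\def\Lie{\mathcal{L}}
\def\veps{\varepsilon}

\title{Globally Hypoelliptic Vector Fields in Dimension Four and on Manifolds with Large First Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Greenfield--Wallach and Katok conjectures assert that a globally hypoelliptic real vector field on a closed, connected, orientable $n$-manifold $M$ is smoothly conjugate to a constant Diophantine field on a torus. We prove this whenever $b_1(M)\geqslant n-2$. In particular, the conjectures hold on every four-manifold whose Betti numbers differ from those of $S^1\times S^3$. We also prove them for arbitrary vector fields on nilmanifolds and on completely solvable solvmanifolds, and we show that no quasi-periodically forced Hamiltonian system and no quasi-periodic flow on a principal bundle with compact, connected, non-abelian group is globally hypoelliptic. No smallness assumption and no restriction on the loss of derivatives is made.
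\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the global hypoellipticity (GH) of a smooth real vector field $X$ on a closed, connected, orientable manifold $M$ of dimension $n\geqslant1$. Up to the factor $i$, such fields include the operators
\begin{equation}\label{L}
L=D_t+C(t,x,D_x),\qquad (t,x)\in\T\times N,
\end{equation}
for which $iC$ is a real time-dependent vector field on $N$. De \'Avila Silva, Gramchev and Kirilov \cite{AGK} study \eqref{L} when $C$ commutes with a fixed elliptic operator. They stress the difficulty of the problem without that hypothesis, and recall the following conjecture of Greenfield and Wallach \cite{GW}, which is equivalent to Katok's conjecture on cohomology-free flows \cite{Kat}.

\begin{conjecture}
If $X$ is (GH), then some diffeomorphism $M\to\T^n$ carries $X$ to a constant Diophantine vector field.
\end{conjecture}

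We prove it when the first Betti number satisfies $b_1(M)\geqslant n-2$. The proof builds on three earlier ideas.

\begin{itemize}
\item[i)] F. and J. Rodriguez Hertz \cite{RR} showed that $X$ fibres over a Diophantine field on a torus of dimension $b_1(M)$. Under our hypothesis the fibres have dimension at most two.

\item[ii)] For three-manifolds with circle fibres, Forni \cite{Fo} and Kocsard \cite{Ko} use the scalar equation $Xu=f$ to straighten the flow along the fibres. For surface fibres the corresponding equation is a system, about which (GH) says nothing directly. Our main observation is that an area-preserving field along the fibres is determined by a flux and a Hamiltonian. The Hamiltonian obeys the scalar equation. The flux obeys an equation on the base, which we solve after showing that (GH) strongly restricts the monodromy. This produces a family of flows commuting with $X$.

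\item[iii)] For three-manifolds with $b_1=1$, the same authors apply the Lefschetz formula to the return map of a transverse surface. In higher dimension there is no such surface. We apply the formula to the commuting flows instead.
\end{itemize}

Greenfield and Wallach proved the conjecture for surfaces and for some homogeneous flows. It holds when $M$ is a torus (Chen and Chi \cite{CC}; see also Luz and dos Santos \cite{LS}), and more generally when $b_1(M)=n$ \cite{RR}. Dimension three was settled by Forni \cite{Fo}, Kocsard \cite{Ko} and Matsumoto \cite{Ma}, using Taubes' proof of the Weinstein conjecture. Flaminio, Forni and F. Rodriguez Hertz \cite{FFR} treated homogeneous flows, and Karaliolios \cite{Kar} treated quasi-periodic cocycles in compact groups in the almost reducible regime.

The results obtained here are the following.
\begin{enumerate}
\item[i.] The conjecture holds if $b_1(M)\geqslant n-2$ (theorem \ref{main}).
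\item[ii.] It holds for $n=4$, unless $M$ has the Betti numbers of $S^1\times S^3$ (corollary \ref{four}).
\item[iii.] It holds for all vector fields, homogeneous or not, on nilmanifolds and completely solvable solvmanifolds (theorem \ref{solv}).
\item[iv.] Quasi-periodically forced Hamiltonian systems, and quasi-periodic flows on principal bundles with compact, connected, non-abelian group, are never (GH) (theorems \ref{ham} and \ref{cocycle}).
\end{enumerate}

For example, if $\Sigma$ is a closed orientable surface other than the torus, then $\T^d\times\Sigma$ carries no (GH) vector field for any $d$. The closed range of $X$ is essential here. Avila, Fayad and Kocsard \cite{AFK} constructed diffeomorphisms of $\T\times S^2$ whose only invariant distributions are the multiples of the volume, and by theorem \ref{main} their suspensions cannot be (GH).

We do not settle dimension four completely. The case $b_1(M)=1$, which includes $S^1\times S^3$, is left open; see remark \ref{open}.

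\section{Functional spaces and the cohomological equation}

All objects are smooth. We write $\T^b=\R^b/\Z^b$, denote the standard basis of $\Z^b$ by $e_1,\dots,e_b$, and denote the flow of $X$ by $\phi_t$. A vector $\omega\in\R^b$ is \emph{Diophantine} if there are $c,\tau>0$ with
\begin{equation}\label{dioph}
|\omega\cdot m|\geqslant c|m|^{-\tau},\qquad m\in\Z^b\setminus\{0\}.
\end{equation}

\begin{definition}
Following \cite{GW,Fo}, $X$ is \emph{(GH)} if every current $U$ of top degree for which $\Lie_XU$ is smooth is itself smooth. It is \emph{cohomology-free} if for every $f\in C^\infty(M)$ there are $u\in C^\infty(M)$ and a constant $c$ with $Xu=f-c$.
\end{definition}

If $X$ preserves a volume form, (GH) has its usual meaning: $u\in\mathcal D'(M)$ and $Xu\in C^\infty(M)$ imply $u\in C^\infty(M)$. The next result is due to Greenfield and Wallach and to Chen and Chi; see \cite[Sections 2 and 3]{Fo}.

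\begin{theorem}\label{equiv}
The field $X$ is (GH) if and only if it is cohomology-free. In that case its flow is minimal and uniquely ergodic, and the invariant probability measure is given by a smooth volume form $\mu$.
\end{theorem}

Thus a (GH) field is a bijection of the Fr\'echet space of smooth functions of mean zero. By the open mapping theorem there is a continuous operator $\G$ on $C^\infty(M)$, preserving real functions, such that
\begin{equation}\label{green}
X\G f=f-\int_M f\,\mu .
\end{equation}
In particular there are an integer $r$ and a constant $C_0$ with
\begin{equation}\label{loss}
\|\G f\|_{C^1}\leqslant C_0\|f\|_{C^r}.
\end{equation}

\begin{lemma}\label{central}
Let $X$ be (GH). A diffeomorphism that commutes with the flow and has a fixed point is the identity. A vector field that commutes with $X$ and has a zero vanishes identically.
\end{lemma}

\begin{proof}
The set of fixed points, or of zeros, is closed, invariant and non-empty, and the flow is minimal.
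\end{proof}

We also need some standard facts about a fibration $p:M\to\T^b$ with connected fibres $F_\theta=p^{-1}(\theta)$. Put $F=F_0$. A vector field $Y$ is a \emph{lift} of $v\in\R^b$ if $dp(Y)\equiv v$, and it is \emph{vertical} if $v=0$. The bracket of two lifts is vertical. A \emph{vertical form} is a smooth section of $\Lambda^k(\ker dp)^*$, and $d_F$ is the exterior derivative along the fibres. The flow of a lift $Y$ maps fibres to fibres, so $\Lie_Y$ acts on vertical forms and commutes with $d_F$.

The spaces $H^k(F_\theta;\R)$ form a vector bundle $\H^k$ over $\T^b$ with a flat connection $\nabla$. Parallel transport along $t\mapsto\theta+tv$ is induced by the flow of any lift $Y$ of $v$, so that
\begin{equation}\label{GM}
\nabla_v[\alpha]=[\Lie_Y\alpha]\qquad\mbox{if } d_F\alpha=0 .
\end{equation}
The monodromy is a representation $\varrho_k$ of $\Z^b$ on $H^k(F;\R)$ that preserves the integral lattice. A \emph{joint eigenvalue} of $\varrho_k$ is a homomorphism $\zeta:\Z^b\to\C^*$ for which some non-zero $a\in H^k(F;\C)$ satisfies $\varrho_k(m)a=\zeta(m)a$ for all $m$.

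Fix a Riemannian metric on $M$. The spaces of harmonic forms on the fibres have constant dimension, so the Hodge decomposition depends smoothly on $\theta$. Hence every smooth section of $\H^k$ is represented by a $d_F$-closed vertical form, and a vertical form that is exact on each fibre equals $d_F\beta$ for some vertical form $\beta$.

\section{(GH) and the first Betti number}

\subsection{Reduction to a fibration}

\begin{theorem}[F. and J. Rodriguez Hertz \cite{RR}]\label{RH}
Let $X$ be (GH) and $b=b_1(M)$. There is a fibration $p:M\to\T^b$, inducing an isomorphism of $H_1(M;\Z)/\mathrm{torsion}$ onto $\Z^b$, such that $X$ is a lift of a Diophantine vector $\omega$.
\end{theorem}

We call $p$ the \emph{canonical fibration}. Its fibres are connected, because $p$ is surjective on fundamental groups. Let $\nu$ be the vertical volume form defined by
\begin{equation}\label{nu}
\mu=\nu\wedge p^*(d\theta_1\wedge\dots\wedge d\theta_b).
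\end{equation}
It orients the fibres, and $\Lie_X\nu=0$. The function $\theta\mapsto\int_{F_\theta}\nu$ is invariant under the linear flow of $\omega$. It is therefore constant, and equal to $1$.

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $M$ be a closed, connected, orientable manifold of dimension $n$ with $b_1(M)\geqslant n-2$. A real vector field $X$ on $M$ is (GH) if and only if some diffeomorphism $M\to\T^n$ carries $X$ to a constant Diophantine vector field.
\end{theorem}

\begin{corollary}\label{four}
Let $X$ be a (GH) vector field on a closed, connected, orientable four-manifold $M$. Then either $X$ is smoothly conjugate to a constant Diophantine field on $\T^4$, or $b_1(M)=1$ and $b_2(M)=0$.
\end{corollary}

\begin{proof}
Since $X$ has no zeros, $0=\chi(M)=2-2b_1(M)+b_2(M)$. So either $b_1(M)\geqslant2$ and theorem \ref{main} applies, or $b_1(M)=1$ and $b_2(M)=0$.
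\end{proof}

\section{Reduction to normal form}

In this section $X$ is (GH). We show that $X$ has constant coefficients in a commuting family of lifts, provided that it preserves a symplectic structure on the fibres.

\begin{definition}
Let $p:M\to\T^b$ be a fibration with connected fibres such that $X$ is a lift of some $\omega\in\R^b$. We call $p$ \emph{symplectic for $X$} if there is a vertical $2$-form $\sigma$, symplectic on each fibre, such that $\Lie_X\sigma=0$ and every $v\in\R^b$ has a lift $Y$ with $\Lie_Y\sigma=0$.
\end{definition}

\begin{theorem}\label{normal}
Let $p$ be symplectic for $X$. Assume that $p$ is the canonical fibration, or that $H^1(F;\R)=0$. Then there are lifts $Y_1,\dots,Y_b$ of $e_1,\dots,e_b$ such that
\begin{equation}\label{nf}
[Y_i,Y_j]=0\qquad\mbox{and}\qquad X=\omega_1Y_1+\dots+\omega_bY_b .
\end{equation}
\end{theorem}

We first bound the growth of the flow. We then determine the monodromy of the canonical fibration and solve the equation for the flux. The fields $Y_j$ are constructed last.

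\subsection{Growth of the flow}

The auxiliary estimate of this subsection comes from the fact that, by \eqref{loss}, the two endpoints of an orbit segment almost determine the segment. Vanishing of the entropy is stated for cohomology-free diffeomorphisms of tori in \cite{dS}. Let $d$ be the Riemannian distance and $v_0=\max|X|$.

\begin{lemma}\label{ends}
There are $c,\rho_0>0$ with the following property. Let $T\geqslant1$ and $0<\rho\leqslant\rho_0$, and suppose that
$$
d(x,y)\leqslant c\rho^{r+1},\qquad d(\phi_Tx,\phi_Ty)\leqslant c\rho^{r+1}.
$$
Then every point of $\{\phi_ty\}_{0\leqslant t\leqslant T}$ is within distance $\rho$ of $\{\phi_tx\}_{0\leqslant t\leqslant T}$.
\end{lemma}

\begin{proof}
Take $\rho_0$ smaller than $v_0$ and than half the injectivity radius. Suppose that $z=\phi_sy$, with $0\leqslant s\leqslant T$, is at distance greater than $\rho$ from the segment of $x$. Choose $f\geqslant0$ supported in the ball $B(z,\rho)$, equal to $1$ on $B(z,\rho/2)$, with $\|f\|_{C^r}\leqslant C_1\rho^{-r}$, where $C_1$ depends only on $M$ and $r$.

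The segment of $x$ misses the support of $f$, while that of $y$ spends time at least $\rho/(2v_0)$ in $B(z,\rho/2)$. With $u=\G f$, equations \eqref{green} and \eqref{loss} give
\begin{align*}
\frac{\rho}{2v_0}&\leqslant\int_0^T\big(f(\phi_ty)-f(\phi_tx)\big)\,dt\\
&=u(\phi_Ty)-u(\phi_Tx)-u(y)+u(x)\leqslant 2C_0C_1c\,\rho .
\end{align*}
This is impossible if $c<(4v_0C_0C_1)^{-1}$.
\end{proof}

\begin{proposition}\label{growth}
We have $\max_{x\in M}\|D\phi_t(x)\|\leqslant e^{o(|t|)}$ as $t\to\pm\infty$.
\end{proposition}

\begin{proof}
We first show that the topological entropy vanishes. Choose $\Lambda>0$ with $d(\phi_tx,\phi_ty)\leqslant e^{\Lambda|t|}d(x,y)$. Fix $0<\veps\leqslant\rho_0$, and for a positive integer $m$ put
$$
T=m^2,\qquad \rho=\veps e^{-\Lambda m},\qquad \eta=c\rho^{r+1}.
$$
Partition $M$ into $O(\eta^{-n})$ cells of diameter at most $\eta$, and sort the points $y$ according to the cells containing $y$ and $\phi_Ty$. This gives $e^{O(m)}$ classes.

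Fix a point $x$ in one class. By lemma \ref{ends}, for every $y$ in the class there are $t_0(y),\dots,t_{m-1}(y)\in[0,T]$ with $d(\phi_{jm}y,\phi_{t_j(y)}x)\leqslant\rho$. Hence
$$
d(\phi_{jm+s}y,\phi_{t_j(y)+s}x)\leqslant\veps,\qquad 0\leqslant s\leqslant m .
$$
If $y,y'$ lie in the class and $|t_j(y)-t_j(y')|\leqslant\veps/v_0$ for all $j$, their orbits therefore stay within $3\veps$ of each other on $[0,T]$. Consequently a $(T,4\veps)$-separated set has at most
$$
e^{O(m)}(1+Tv_0/\veps)^m=e^{o(T)}
$$
points, and the topological entropy is zero.

Pesin's formula \cite{Pe} states that the entropy of a smooth invariant volume is the integral of the sum of the positive Lyapunov exponents. Thus $\mu$ has no positive exponent. Put $a_t(x)=\log\|D\phi_t(x)\|$. Given $\delta>0$, the subadditive ergodic theorem provides an integer $k\geqslant1$ with $\int a_k\,\mu<\delta k$. Cut $[0,t]$ into blocks of length $k$ starting at $s\in[0,k]$, use subadditivity, and average over $s$. This gives
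$$
a_t(x)\leqslant\frac1k\int_0^ta_k(\phi_sx)\,ds+C_k .
$$
By unique ergodicity the right-hand side is at most $2\delta t$ for large $t$, uniformly in $x$. The same argument applies to $-X$.
\end{proof}

\subsection{The monodromy}

In this subsection and the next, $p$ is the canonical fibration.

\begin{proposition}\label{roots}
For every $k$, each joint eigenvalue of $\varrho_k$ takes values in the roots of unity.
\end{proposition}

\begin{proof}
Give $\H^k$ the $L^2$ norm of the harmonic representative. That representative minimizes the $L^2$ norm in its class, and its supremum is bounded by a constant times its $L^2$ norm, uniformly in $\theta$. Parallel transport along a segment of direction $\omega$ is induced by $\phi_t$. By proposition \ref{growth} it has norm at most $e^{o(|t|)}$.

Choose $m(t)\in\Z^b$ at bounded distance from $t\omega$. The loop $m(t)$ is homotopic to the segment from $0$ to $t\omega$ followed by a path of bounded length. Hence $\|\varrho_k(m(t))\|\leqslant e^{o(|t|)}$ as $t\to\pm\infty$. For a joint eigenvalue $\zeta$ we have
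$$
\log|\zeta(m(t))|=t\sum_j\omega_j\log|\zeta(e_j)|+O(1),
$$
and therefore
\begin{equation}\label{logs}
\sum_j\omega_j\log|\zeta(e_j)|=0 .
\end{equation}

The numbers $\zeta(e_j)$ are eigenvalues of invertible integer matrices with integer inverses. So they are units of the number field $K$ that they generate. For each embedding $\iota:K\to\C$, the homomorphism $\iota\circ\zeta$ is again a joint eigenvalue, since the matrices have rational entries. Let $\ell(z)=(\log|\iota z|)_\iota$. Applying \eqref{logs} to every $\iota\circ\zeta$ yields
$$
\sum_j\omega_j\,\ell(\zeta(e_j))=0 .
$$
By Dirichlet's unit theorem, $\ell$ maps the units of $K$ onto a discrete subgroup of a Euclidean space, and its kernel consists of roots of unity. A basis of that subgroup is linearly independent over $\R$. Expanding the vectors $\ell(\zeta(e_j))$ in such a basis gives integer linear relations among the $\omega_j$, and these are trivial by \eqref{dioph}. Thus $\ell(\zeta(e_j))=0$ for every $j$.
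\end{proof}

The next proof rests on the fact that Heisenberg nilflows are not (GH), which goes back to \cite{GW}; see also \cite{FF}. We give a direct argument.

\begin{proposition}\label{cup}
The map $p^*:H^2(\T^b;\R)\to H^2(M;\R)$ is injective.
\end{proposition}

\begin{proof}
The kernel is defined over $\Q$. If it is not zero, there is a non-trivial Hermitian line bundle $E$ over $\T^b$ such that $p^*E$ is trivial. Give $E$ a unitary connection $\nabla^E$ of constant curvature:
$$
[\nabla^E_v,\nabla^E_w]=i\,\Theta(v,w),\qquad v,w\in\R^b,
$$
where $\Theta/2\pi$ is a non-zero antisymmetric integer matrix. Use the same notation for the induced connection on $p^*E$.

Let $\xi$ be a unit section of $p^*E$. Then $\nabla^E_X\xi=if\xi$ with $f$ real. Replacing $\xi$ by $e^{-i\G f}\xi$, we may assume that $\nabla^E_X\xi=ic\,\xi$ for a real constant $c$. Put $A=\nabla^E_\omega-ic$, acting on smooth sections of $E$, and define
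$$
(Ph)(\theta)=\int_{F_\theta}h\,\xi\,\nu\ \in E_\theta,\qquad h\in C^\infty(M).
$$
Since the flow preserves $\nu$, we have $AP=PX$. In particular $AP1=0$, so $|P1|$ is invariant under the linear flow and hence constant. As $E$ is non-trivial, $P1=0$.

For a smooth section $s$ of $E$, write $p^*s=h_s\xi$. Then $Ph_s=s$. By \eqref{green}, the operator $Rs=P\G h_s$ satisfies $ARs=s$, and it is continuous in the $C^\infty$ topology.

By \eqref{dioph} there is $v$ with $\Theta(v,\omega)=1$. Let $U_\lambda=\exp(\lambda\nabla^E_v)$ be the unitary group of parallel translations in the direction $v$. Since $[\nabla^E_v,A]=i$, we have $U_\lambda AU_{-\lambda}=A+i\lambda$. Hence
\begin{equation}\label{resolvent}
s=(A+i\lambda)w_\lambda,\qquad w_\lambda=U_\lambda RU_{-\lambda}s,
\end{equation}
and $w_\lambda$ is bounded in $L^2$ when $\lambda$ stays in a bounded set.

On smooth sections, $A$ agrees with the generator $iS$ of the unitary group $e^{-ict}\exp(t\nabla^E_\omega)$. By \eqref{resolvent}, the spectral measure of $s$ for the self-adjoint operator $S$ gives mass at most $\veps^2\|w_\lambda\|^2_{L^2}$ to $[-\lambda-\veps,-\lambda+\veps]$. A bounded interval is covered by $O(1/\veps)$ such intervals, so it has mass zero. Thus $s=0$, which is absurd because $s$ was arbitrary.
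\end{proof}

\begin{corollary}\label{noinv}
The trivial homomorphism is not a joint eigenvalue of $\varrho_1$.
\end{corollary}

\begin{proof}
The Serre spectral sequence of $p$, with real coefficients, gives the exact sequence
$$
H^1(\T^b)\longrightarrow H^1(M)\longrightarrow H^1(F)^{\Z^b}\longrightarrow H^2(\T^b)\longrightarrow H^2(M).
$$
The first map is onto by theorem \ref{RH}, and the last is injective by proposition \ref{cup}. So $H^1(F;\R)$, and hence $H^1(F;\C)$, has no non-zero invariant vector.
\end{proof}

\subsection{The equation for the flux}

\begin{proposition}\label{flux}
The operator $\nabla_\omega$ is a bijection of the space of smooth sections of $\H^1$.
\end{proposition}

\begin{proof}
It is enough to treat the complexified bundle. Commuting matrices can be triangularized simultaneously, and the diagonal characters are their joint eigenvalues. So the bundle has a filtration by flat subbundles whose successive quotients are flat line bundles, with joint eigenvalues of $\varrho_1$ as monodromies. By induction on the filtration, it suffices to treat one such line bundle.

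By proposition \ref{roots} and corollary \ref{noinv}, its monodromy is non-trivial and of finite order. Its smooth sections are therefore the series
$$
\sum_{m\in\Z^b}c_m\,e^{2\pi i(m+\kappa)\cdot\theta}
$$
with rapidly decreasing coefficients, for a fixed $\kappa\in\Q^b\setminus\Z^b$. The operator $\nabla_\omega$ multiplies $c_m$ by $2\pi i\,\omega\cdot(m+\kappa)$. If $q$ is a positive integer with $q\kappa\in\Z^b$, then $q(m+\kappa)$ is a non-zero integer vector. By \eqref{dioph},
$$
|\omega\cdot(m+\kappa)|\geqslant c'(1+|m|)^{-\tau},
$$
so this multiplication is invertible on rapidly decreasing sequences.
\end{proof}

\subsection{Proof of theorem \ref{normal}}

Under either hypothesis of the theorem, $\nabla_\omega$ is bijective on sections of $\H^1$.

Let $\mathfrak s$ be the Lie algebra of lifts that preserve $\sigma$. A vertical field $V$ belongs to $\mathfrak s$ exactly when $\iota_V\sigma$ is $d_F$-closed. We call
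$$
\Phi(V)=[\iota_V\sigma]
$$
its \emph{flux}. Every smooth section of $\H^1$ is the flux of some $V$. Moreover, $\Phi(V)=0$ exactly when $V=V_h$ for a real function $h\in C^\infty(M)$, where $V_h$ is the vertical field defined by $\iota_{V_h}\sigma=d_Fh$. Since $\Lie_X\sigma=0$, we have $\iota_{[X,V]}\sigma=\Lie_X\iota_V\sigma$. Together with \eqref{GM} this gives
\begin{equation}\label{brackets}
\Phi([X,V])=\nabla_\omega\Phi(V),\qquad [X,V_h]=V_{Xh}.
\end{equation}

Fix $j$ and choose a lift $Z\in\mathfrak s$ of $e_j$. The field $[X,Z]$ is vertical and lies in $\mathfrak s$. Choose a vertical $V\in\mathfrak s$ with
$$
\nabla_\omega\Phi(V)=-\Phi([X,Z]).
$$
By \eqref{brackets}, the field $[X,Z+V]$ has zero flux, so it equals $V_h$ for some $h$. Set
$$
Y_j=Z+V-V_{\G h}.
$$
This is a lift of $e_j$ in $\mathfrak s$. Since $h-X\G h$ is constant,
$$
[X,Y_j]=V_{h-X\G h}=0 .
$$

Now let $W\in\mathfrak s$ be any vertical field commuting with $X$. By \eqref{brackets}, $\nabla_\omega\Phi(W)=0$. Hence $\Phi(W)=0$ and $W=V_h$ for some $h$. This field vanishes at a maximum point of $h$, so $W=0$ by lemma \ref{central}. The fields $[Y_i,Y_j]$ and $X-\sum_j\omega_jY_j$ are vertical, lie in $\mathfrak s$ and commute with $X$. They therefore vanish, which is \eqref{nf}. \qed

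\section{Proof of theorem \ref{main}}

We first draw the consequences of the normal form, and then examine the possible fibres.

\subsection{Periodic points of the holonomy}

Suppose that $X$ is (GH) and that \eqref{nf} holds for lifts $Y_j$ of $e_j$. These fields generate an action $\psi$ of $\R^b$ on $M$ with
$$
p\circ\psi_v=p+v,\qquad \phi_t=\psi_{t\omega}.
$$
For $m\in\Z^b$ the diffeomorphism $\psi_m$ preserves $F$. Let $g_m$ be its restriction. Then $g_m^*=\varrho_k(m)^{-1}$ on $H^k(F;\R)$. Lemma \ref{central} gives
\begin{equation}\label{free}
g_m\mbox{ has a fixed point}\quad\Longrightarrow\quad\psi_m=\mathrm{id}.
\end{equation}

\begin{proposition}\label{periodic}
If each of $g_{e_1},\dots,g_{e_b}$ has a periodic point, then $F$ is a point. This is the case whenever $\chi(F)\neq0$.
\end{proposition}

\begin{proof}
By \eqref{free} there is an integer $q\geqslant1$ with $\psi_{qe_j}=\mathrm{id}$ for all $j$. The action then factors through the torus $\R^b/q\Z^b$, so its orbits are compact submanifolds of dimension $b$. Each contains an orbit of $X$, which is dense. Hence $n=b$, and the connected fibre $F$ is a point.

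The second assertion is Fuller's theorem \cite{Fu}, whose proof we recall. If a diffeomorphism of $F$ has no periodic point, the Lefschetz numbers of all its positive powers vanish. Its eigenvalues on even and on odd cohomology, all of which are non-zero, then agree with multiplicities. So $\chi(F)=0$.
\end{proof}

\subsection{Fibres of dimension at most two}

Constant Diophantine fields are (GH), as Fourier series show. Conversely, let $X$ be (GH) and let $p$ be the canonical fibration. By hypothesis $\dim F=n-b\leqslant2$. If $F$ is a point, then $p$ is the required diffeomorphism. We exclude the other cases.

\smallskip\noindent\emph{The fibre is a circle.} The monodromy preserves the orientation given by $\nu$, so it acts trivially on $H^1(F;\R)=\R$. This contradicts corollary \ref{noinv}.

\smallskip\noindent\emph{The fibre is a surface.} We claim that $p$ is symplectic for $X$, with $\sigma=\nu$. We already know that $\Lie_X\nu=0$. Let $Z$ be any lift of $v\in\R^b$. All fibres have area $1$, so $\int_{F_\theta}\Lie_Z\nu=0$ for every $\theta$. Hence $\Lie_Z\nu=d_F\beta$ for some vertical $1$-form $\beta$. If $V$ is the vertical field with $\iota_V\nu=-\beta$, then $Z+V$ is a lift of $v$ preserving $\nu$. This proves the claim, and theorem \ref{normal} applies.

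If $\chi(F)\neq0$, proposition \ref{periodic} gives a contradiction.

If $\chi(F)=0$, then $F$ is a two-torus and $\varrho_1$ takes values in $SL(2,\Z)$. Let $\zeta$ be a joint eigenvalue. By corollary \ref{noinv} there is $m\in\Z^b$ with $\zeta(m)\neq1$. The eigenvalues of $g_m^*$ on $H^1(F;\C)$ are $\zeta(m)$ and $\zeta(m)^{-1}$. Thus the Lefschetz number of $g_m$ is
$$
(1-\zeta(m))(1-\zeta(m)^{-1})\neq0 .
$$
So $g_m$ has a fixed point, and by \eqref{free} it is the identity. This contradicts $\zeta(m)\neq1$ and completes the proof. \qed

\section{The hypothesis on the first Betti number}

The assumption $b_1(M)\geqslant n-2$ was used only in the last subsection. The results on the monodromy hold for every (GH) field, and they give topological obstructions in all dimensions. For instance, $H^2(\T^b)=\Lambda^2H^1(\T^b)$, so proposition \ref{cup} can be restated as follows.

\begin{corollary}
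If $M$ carries a (GH) vector field, then the cup product $\Lambda^2H^1(M;\R)\to H^2(M;\R)$ is injective.
\end{corollary}

For some manifolds these obstructions already decide the conjecture. A solvable Lie group $S$ is \emph{completely solvable} if every operator $\mathrm{ad}\,Z$, for $Z$ in its Lie algebra, has real eigenvalues. Nilpotent groups are examples.

\begin{theorem}\label{solv}
Suppose that $M$ is aspherical and that $\Gamma=\pi_1(M)$ is a lattice in a simply connected, completely solvable Lie group $S$. Then every (GH) vector field on $M$ is smoothly conjugate to a constant Diophantine field on a torus.
\end{theorem}

\begin{proof}
By the homotopy sequence of the canonical fibration, $F$ is aspherical and $\Gamma_0=\pi_1(F)$ is the kernel of $\Gamma\to\Z^b$. Every element of $\Gamma_0$ has a positive power in $[\Gamma,\Gamma]$. Since $S/[S,S]$ is torsion-free, $\Gamma_0$ is contained in the simply connected nilpotent group $[S,S]$.

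By Malcev's theory \cite[Chapter II]{Ra}, $\Gamma_0$ is a lattice in the smallest closed connected subgroup $N_0$ of $[S,S]$ containing it, and
$$
H^1(F;\R)=\mathrm{Hom}(\Gamma_0,\R)=(\mathfrak n_0/[\mathfrak n_0,\mathfrak n_0])^*,
$$
where $\mathfrak n_0$ is the Lie algebra of $N_0$. The group $\Gamma$ normalizes $N_0$, and the monodromy is induced by $\mathrm{Ad}(\Gamma)$. Its eigenvalues are positive because $S$ is completely solvable.

By proposition \ref{roots}, every joint eigenvalue of $\varrho_1$ is then trivial. By corollary \ref{noinv} there is no such eigenvalue, so $H^1(F;\R)=0$. As $\mathfrak n_0$ is nilpotent, it follows that $\mathfrak n_0=0$. Thus $F$ is closed and contractible, hence a point.
\end{proof}

\begin{remark}\label{open}
In the four-dimensional case left open by corollary \ref{four}, the canonical fibration has base $\T^1$ and a three-dimensional fibre. A volume-preserving field on a three-manifold has a $1$-form as its potential, rather than a function. The scalar equation \eqref{green} then no longer gives commuting fields, and our method does not decide this case.
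\end{remark}

\section{Remarks on time-dependent coefficients}

\subsection{Periodic coefficients}

Let $N$ be a closed, connected, orientable manifold with a volume form $dx$. Let $L$ be the operator \eqref{L}, where $iC(t,x,D_x)$ is a real vector field on $N$ preserving $dx$. Then $iL$ is a real volume-preserving field on $\T\times N$, and (GH) has the same meaning here as in \cite{AGK}. Since $b_1(\T\times N)=b_1(N)+1$, theorem \ref{main} gives the following characterization, with no commutation hypothesis.

\begin{corollary}
Suppose that $b_1(N)\geqslant\dim N-2$. Then $L$ is (GH) if and only if $iL$ is smoothly conjugate to a constant Diophantine field on a torus. This applies to every three-manifold $N$ that is not a rational homology sphere.
\end{corollary}

\subsection{Quasi-periodic coefficients}

The normal form also applies to fibres of large dimension when they carry an invariant symplectic structure.

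\begin{theorem}\label{ham}
Let $(F,\sigma)$ be a closed, connected symplectic manifold of positive dimension, let $\omega\in\R^d$, and let $H$ be a smooth real function on $\T^d\times F$. Then $X=\omega\cdot\partial_\theta+V_H$ is not (GH).
\end{theorem}

\begin{proof}
Suppose that it is. Put $w_j=\G(\partial_{\theta_j}H)$ and $Y_j=\partial_{\theta_j}+V_{w_j}$. Since $[X,\partial_{\theta_j}]=-V_{\partial_{\theta_j}H}$ and $[X,V_{w_j}]=V_{Xw_j}$, we have $[X,Y_j]=0$. The fields
$$
[Y_i,Y_j]=V_{Y_iw_j-\partial_{\theta_j}w_i},\qquad X-\sum_j\omega_jY_j=V_{H-\sum_j\omega_jw_j}
$$
commute with $X$ and vanish at a maximum point of their Hamiltonians. By lemma \ref{central} they are zero, so \eqref{nf} holds.

The map $g_{e_j}$ is the time-one map of the Hamiltonian $w_j(te_j,\cdot)$. By the theorem of Fukaya and Ono \cite{FO} and Liu and Tian \cite{LT}, a Hamiltonian diffeomorphism of a closed symplectic manifold with non-degenerate fixed points has at least $\sum_kb_k(F)$ fixed points. In particular every Hamiltonian diffeomorphism has one. Proposition \ref{periodic} now shows that $F$ is a point, a contradiction.
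\end{proof}

\begin{theorem}\label{cocycle}
Let $G$ be a compact, connected, non-abelian Lie group and let $Q\to\T^d$ be a principal $G$-bundle. No $G$-invariant lift of a constant vector field is (GH) on $Q$.
\end{theorem}

\begin{proof}
Suppose that such a lift is (GH), and let $T$ be a maximal torus of $G$. The lift projects to a field $X$ on $Q/T$. A factor of a cohomology-free field under a fibration is cohomology-free \cite[Proposition 1.3]{RR}, so $X$ is (GH).

The fibre $G/T$ of $Q/T\to\T^d$ is simply connected, has positive dimension, and has non-zero Euler characteristic. It also carries a $G$-invariant symplectic form, which defines a vertical symplectic form $\sigma$ on $Q/T$. Every $G$-invariant lift on $Q$ induces a lift preserving $\sigma$, and a principal connection provides such a lift for every $v\in\R^d$. So the fibration is symplectic for $X$. Theorem \ref{normal} and proposition \ref{periodic} give a contradiction.
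\end{proof}

The suspension of a cohomology-free diffeomorphism is cohomology-free \cite[Section 4]{RR}. Hence no diffeomorphism
$$
(\theta,g)\longmapsto(\theta+\alpha,A(\theta)g)
$$
of $\T^d\times G$, with $G$ as above and $A:\T^d\to G$ smooth, is cohomology-free. When the fibre is the group itself, this removes the almost reducibility assumption of \cite{Kar}.

\end{document}
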